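\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\mld}{mld}

\begin{document}

\title{Singular loci of discriminants and the range of Schl\"afli's method}
\author{Claude}
\date{Autonomous unpublished manuscript}

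\begin{abstract}
Schl\"afli's method detects a non-transverse intersection of $r+1$ hyperplane sections of a projective variety by taking the discriminant of a discriminant. It gives the mixed discriminant, with no extra factor, exactly when the singular locus of the dual hypersurface has codimension at least $r+2$ in the dual projective space.

We determine all values of this codimension for smooth varieties. Apart from quadrics, whose duals are smooth, they are $2,3,4,5,6,7,10$ and $11$. The value $10$ characterizes the Cayley plane and its projection, and the value $11$ characterizes the Freudenthal variety $E_7/P_7$. This gives the complete list of smooth varieties on which the method is exact for seven or more equations.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subsetneq\PP^N=\PP(V)$ be a smooth irreducible complex projective variety of dimension $n\ge1$, contained in no hyperplane. The linear forms that cut out a singular section of $X$ fill the dual variety $X^\nu\subset(\PP^N)^\nu$. We assume throughout that $X$ is \emph{non-defective}, that is, that $X^\nu$ is a hypersurface. Its equation $D_X$ is the \emph{discriminant} of $X$, and we put $d=\deg D_X$.

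To decide whether two quadrics with symmetric matrices $M_0,M_1$ meet transversally, one computes the discriminant of the binary form $\det(\lambda_0M_0+\lambda_1M_1)$. Schl\"afli applied this classical device to hyperdeterminants \cite[Ch.~14]{GKZ}, and it makes sense for any $X$. Fix $1\le r\le n$. The tuples of linear forms $(p_0,\dots,p_r)$ with a common zero on $X$ at which their differentials are dependent form an irreducible hypersurface, the cone over the dual of $\PP^r\times X$ \cite{WZ94}. Its equation is the \emph{mixed discriminant} $MD_{r,X}$. The \emph{iterated discriminant} $ID_{r,X}$ is the discriminant of $D_X(\lambda_0p_0+\dots+\lambda_rp_r)$, regarded as a form of degree $d$ in $\lambda$. We say that Schl\"afli's method is \emph{exact} if $ID_{r,X}$ is a nonzero constant multiple of $MD_{r,X}$.

\begin{definition}
We denote by $\sigma(X)$ the codimension of $\sing(X^\nu)$ in $(\PP^N)^\nu$, with $\sigma(X)=\infty$ if $X^\nu$ is smooth.
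\end{definition}

The method is exact if and only if $\sigma(X)\ge r+2$. Dickenstein, Di Rocco and Morrison \cite{DDM} proved this for toric varieties, and we recall the argument in general in Proposition~\ref{prop:exact}. The problem is therefore to know how small the singular locus of a discriminant can be.

This has been studied one family at a time. Weyman and Zelevinsky \cite{WZ96} treated Segre varieties, and Holweck \cite{Ho} determined the Grassmannians with $\sigma\ge3$. Veronese varieties, many Segre--Veronese varieties and smooth toric surfaces are treated in \cite{DDM}. For threefolds, $\sigma\ge3$ forces the monodromy group of the hyperplane sections to have order two, and Lvovski \cite{Lv} listed the threefolds with this property. Zak \cite{Za} classified the varieties with $d=3$. In general, it is classical that $\sigma(X)=\infty$ only for quadric hypersurfaces, which are also the only varieties with $d=2$. As far as we know, no uniform upper bound was known for the remaining varieties. Our main result gives the sharp bound, all possible values, and the extremal cases.

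\begin{theorem}\label{th:main}
Let $X\subset\PP^N$ be smooth, nondegenerate and non-defective, and not a quadric.
\begin{enumerate}
\item We have $\sigma(X)\in\{2,3,4,5,6,7,10,11\}$, and each of these values occurs.
\item $\sigma(X)=10$ if and only if $X$ is the Cayley plane $E_6/P_1\subset\PP^{26}$ or its isomorphic projection to $\PP^{25}$.
\item $\sigma(X)=11$ if and only if $X$ is the Freudenthal variety $E_7/P_7\subset\PP^{55}$.
\item If $\sigma=\sigma(X)\ge5$, then $\sing(X^\nu)$ is irreducible, and $X$ is a Fano manifold with Picard group generated by $\mathcal O_X(1)$, of dimension $(\sigma-2)(d-1)$ and index $(\sigma-2)d/2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $X$ be smooth, nondegenerate and non-defective, and let $6\le r\le n$. Schl\"afli's method for $r+1$ equations on $X$ is exact if and only if one of the following holds:
\begin{enumerate}
\item $X$ is a quadric;
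\item $X$ is the Cayley plane or its isomorphic projection, and $r\le8$;
\item $X$ is the Freudenthal variety, and $r\le9$.
\end{enumerate}
\end{corollary}

The proof rests on the numerical identity
\begin{equation}\label{eq:twelve}
(\sigma(X)-2)\,d=12\,(d-1),
\end{equation}
which we establish for $9\le\sigma(X)<\infty$. It comes from viewing the conormal variety both as a projective bundle over $X$ and as a blow-up of $X^\nu$.

The closest earlier work is Fedorov's study of \emph{defective} varieties \cite{Fe}. To classify smooth varieties with smooth dual, he compares the Chern characters given by the two projective bundle structures of the conormal variety. He controls them in degree three by the Barth--Larsen theorem, and then passes to the lines through a general point. Our proof has the same outline. Here, however, the second projection is birational onto a singular hypersurface, whose singularities must first be determined, and the codimension of $X$ is too large for Barth--Larsen to apply. Chern class constraints on hypersurfaces with a smooth singular scheme go back to Aluffi \cite{Al}.

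Section~\ref{sec:examples} presents examples that realize all the values in Theorem~\ref{th:main}. In Section~\ref{sec:conormal} we show that, for $\sigma(X)\ge5$, the hypersurface $X^\nu$ has transversal ordinary double points outside a set of high codimension. Section~\ref{sec:lines} contains a substitute for Barth--Larsen that depends on the Fano index instead of the codimension. We prove \eqref{eq:twelve} in Section~\ref{sec:chern}, Theorem~\ref{th:main} in Section~\ref{sec:small}, and Corollary~\ref{cor:main} in Section~\ref{sec:range}.

We do not classify the varieties with $\sigma(X)\le7$. In the range covered by part (4), the homogeneous examples suggest the following.

\begin{conjecture}
Up to isomorphic projection, the varieties with $5\le\sigma(X)\le7$ are the Grassmannians $G(3,6)$ and $G(2,2k)$, $k\ge3$, and the spinor varieties of dimensions $15$ and $21$.
\end{conjecture}

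Cohomology has rational coefficients unless we say otherwise, and $b_i$ denotes a Betti number.

\section{Motivating examples}\label{sec:examples}

The first example shows the usual behavior. The others come from the composition algebras, of dimensions $a=1,2,4,8$.

\begin{example}\label{ex:cubic}
If $X$ is the twisted cubic, then $D_X$ is the discriminant of a binary cubic. It is singular along the curve of perfect cubes in $\PP^3$, so $\sigma(X)=2$.
\end{example}

\begin{example}\label{ex:severi}
The Severi varieties $v_2(\PP^2)$, $\PP^2\times\PP^2$, $G(2,6)$ and $E_6/P_1$ have dimension $2a$ in $\PP^{3a+2}$. The discriminant is the determinant of a Hermitian $3\times3$ matrix, and it is singular along the matrices of rank one \cite{Za,LM}. Hence $\sigma(X)=a+2$, which gives the values $3,4,6,10$.

The secant variety of $X$ is a cubic hypersurface, and the points $o$ outside it form one orbit. Thus $X$ has just one isomorphic projection, whose dual is $X^\nu\cap o^\perp$. Since $o\notin X$, the hyperplane $o^\perp$ is transverse to the smooth locus of $X^\nu$. It does not contain $\sing(X^\nu)$, so the projection has the same value of $\sigma$.
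\end{example}

\begin{example}\label{ex:freud}
The Lagrangian Grassmannian $LG(3,6)$, the Grassmannian $G(3,6)$, the spinor variety of dimension $15$ and $E_7/P_7$ have dimension $3a+3$ in $\PP^{6a+7}$, and their secant varieties fill the space. The discriminant is a quartic whose singular locus has dimension $5a+4$ \cite{LM}. Hence $\sigma(X)=a+3$, which gives the values $4,5,7,11$.
\end{example}

In both series, \eqref{eq:twelve} holds for $a=8$ and fails for smaller $a$.

\section{The conormal variety and the singularities of the discriminant}\label{sec:conormal}

In this section we prove Theorem~\ref{th:main}(4) and describe $X^\nu$ near most of its singular points.

Put $c=N-n$. The conormal variety $\Gamma\subset X\times X^\nu$ consists of the pairs $([x],[f])$ such that the hyperplane $f=0$ is tangent to $X$ at $[x]$. It is the $\PP^{c-1}$-bundle of lines in $N_{X/\PP^N}^*(1)$. Let $\pi:\Gamma\to X^\nu$ be the second projection, and let $h$ and $\xi$ be the hyperplane classes of $\PP^N$ and $(\PP^N)^\nu$. Then
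\begin{equation}\label{eq:K}
K_\Gamma=2K_X+(n+1)h-c\,\xi .
\end{equation}
Choose local lifts $x:\Gamma\to V$ and $f:\Gamma\to V^*$. From $\langle f,x\rangle=\langle f,\dd x\rangle=0$ we get
\begin{equation}\label{eq:legendre}
\langle \dd f,x\rangle=0 .
\end{equation}
By biduality, $\Gamma$ is the closure of the graph of the Gauss map of $X^\nu$. So $\pi$ is the blow-up of the ideal generated by the partial derivatives of $D_X$, and
\begin{equation}\label{eq:grad}
\nabla D_X(f)=g\,x
\end{equation}
for a regular function $g$. These functions define an effective divisor
\[
E\sim(d-1)\xi-h
\]
on $\Gamma$, whose support is $\pi^{-1}(\sing(X^\nu))$.

Call a point of $X^\nu$ \emph{ordinary of rank $s$} if $X^\nu$ has there a local analytic equation $u_1^2+\dots+u_s^2=0$. Near such a point, with $s\ge3$, the map $\pi$ is the blow-up of the smooth variety $\sing(X^\nu)$. Its nontrivial fibers are smooth quadrics of dimension $s-2$ in $X$, and
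\begin{equation}\label{eq:discrepancy}
K_\Gamma=\pi^*K_{X^\nu}+(s-3)E .
\end{equation}

\begin{lemma}\label{lem:hessian}
Suppose that $\sing(X^\nu)$ has codimension $s\ge3$ in $(\PP^N)^\nu$ at a point $z$. If the points of $\pi^{-1}(z)$ at which the scheme $E$ is smooth form a set of dimension at least $s-2$, then $z$ is ordinary of rank $s$.
\end{lemma}

\begin{proof}
Let $H:V^*\to V$ be the Hessian of $D_X$ at $z$, and let $\rho$ be its rank. At a smooth point $([x],z)$ of $E$, choose a tangent vector $v$ to $\Gamma$ with $\dd g(v)=1$, and put $w=\dd f(v)$. Differentiating \eqref{eq:grad} gives $H(w)=x$, and \eqref{eq:legendre} gives $\langle w,H(w)\rangle=0$. The points $[H(w)]$ with $\langle w,H(w)\rangle=0$ form a quadric of dimension $\rho-2$. Hence $\rho\ge s$.

By the splitting lemma, $X^\nu$ has a local equation $u_1^2+\dots+u_\rho^2+G(u_{\rho+1},\dots,u_N)=0$. Its singular locus lies in $\{u_1=\dots=u_\rho=G=0\}$ and has codimension $s$. Thus $\rho=s$ and $G=0$.
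\end{proof}

From now until the end of Section~\ref{sec:small} we assume $5\le\sigma(X)<\infty$, and we write
\[
m=\sigma(X)-2\ge3,\qquad e=d-1\ge2,\qquad Z=\sing(X^\nu).
\]

\begin{proposition}\label{prop:structure}
The divisor $E$ is reduced and irreducible and dominates $X$, and the general point of $Z$ is ordinary of rank $m+2$. Moreover $\Pic X=\Z h$ and
\[
n=me,\qquad -K_X=\frac{n+m}{2}\,h .
\]
\end{proposition}

\begin{proof}
The Gauss map of a smooth hypersurface is finite, whereas $\pi$ contracts $E$. So $c\ge2$ and $\Pic\Gamma=\Pic X\oplus\Z\xi$.

Let $E_i$ be the prime components of $E$. Let $Z_i=\pi(E_i)$ have codimension $m_i+2$, so that $m_i\ge3$, and let $z_i\in Z_i$ be general. The annihilator of the embedded tangent space of $Z_i$ at $z_i$ is a linear space $\Pi_i\subset\PP^N$ of dimension $m_i+1$. Apply \eqref{eq:legendre} and generic smoothness to each component of $\pi^{-1}(Z_i)$ that dominates $Z_i$. This gives
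\[
\pi^{-1}(z_i)\subset\Pi_i .
\]
The set $\Phi_i=E_i\cap\pi^{-1}(z_i)$ has pure dimension $m_i$, so it is a hypersurface in $\Pi_i$. By the Lefschetz theorem, every hypersurface $\Phi$ in a projective space of dimension at least four, even a reducible one, has $H^2(\Phi,\Z)=\Z h$. Hence $E_i|_{\Phi_i}=-a_ih$ with $a_i\in\Z$.

We have $a_i>0$. Indeed, cut $\Gamma$ by $N-m_i-2$ general hyperplanes of class $\xi$ and $m_i-1$ of class $h$. On the resulting smooth surface $\pi$ is generically finite and contracts the curve cut out by $E_i$. This curve therefore has negative self-intersection.

\smallskip
\emph{The $Z_i$ are distinct.} Suppose $Z_i=Z_j$ with $i\ne j$, and take $z_i=z_j$. Then $E_i$ restricts to $-a_ih$ on the whole hypersurface $\Phi_i\cup\Phi_j$. This is impossible, because $\Phi_j\not\subset E_i$.

\smallskip
\emph{If $Z_i$ is a component of $Z$, then $z_i$ is ordinary.} Near $\pi^{-1}(z_i)$ we have $E=kE_i$ for some $k\ge1$. Since $E|_{\Phi_i}=-h$, we get $ka_i=1$. So $k=1$ and Lemma~\ref{lem:hessian} applies. By \eqref{eq:K} and \eqref{eq:discrepancy}, a line $\ell_i$ in the quadric $\Phi_i$ satisfies
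\begin{equation}\label{eq:li}
E_i\cdot\ell_i=-1,\qquad E_j\cdot\ell_i=0\ \ (j\ne i),\qquad -K_X\cdot\ell_i=\frac{n+m_i}{2}.
\end{equation}

\smallskip
\emph{Every $Z_j$ is a component of $Z$.} Otherwise $Z_j\subsetneq Z_i$ for a component $Z_i$. The lines $\ell_i$ specialize to a line $\ell\subset\pi^{-1}(z_j)\subset\Pi_j$ with $E_j\cdot\ell=0$. This line meets the hypersurface $\Phi_j$, so it is contained in $E_j$. But then $E_j\cdot\ell=-a_j<0$.

\smallskip
\emph{There is only one $E_i$.} The divisor $E$ has degree $e>0$ on the fibers of $\Gamma\to X$, so some component $E_1$ dominates $X$. Hence $X$ is covered by lines numerically equivalent to $\ell_1$. Suppose that there is a second component $E_2$, and take $x\in\ell_2$. For $i=1,2$, the lines in $X$ through $x$ that are numerically equivalent to $\ell_i$ form a closed subset of $\PP(T_xX)=\PP^{n-1}$ of dimension at least $-K_X\cdot\ell_i-2\ge(n-1)/2$. The two subsets meet, so $\ell_1\equiv\ell_2$ on $X$. Since $\xi\cdot\ell_i=0$, also $\ell_1\equiv\ell_2$ on $\Gamma$. This contradicts \eqref{eq:li}.

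\smallskip
It follows that $K_\Gamma=(d-N-1)\xi+(m-1)(e\xi-h)$. Comparison with \eqref{eq:K} gives $n=me$ and $-2K_X=(n+m)h$, where $n+m$ is even by \eqref{eq:li}. A Fano $n$-fold of index greater than $n/2+1$ has Picard number one \cite{Wi}. Since $X$ contains a line, $\Pic X=\Z h$.
\end{proof}

\begin{proposition}\label{prop:ordinary}
The points of $Z$ that are not ordinary form a closed set $W$ of codimension at least $2m+2$ in $(\PP^N)^\nu$.
\end{proposition}

\begin{proof}
The set $W$ is the proper closed subset of $Z$ on which the Hessian has rank less than $m+2$. Assume that it is not empty. Every component of every fiber of $E\to Z$ has dimension at least $m$. By Lemma~\ref{lem:hessian}, $E$ is therefore singular at all points of $\pi^{-1}(W)$, a set of codimension at least two in $\Gamma$.

The hypersurface $X^\nu$ is normal. Let $v$ be a divisorial valuation of $X^\nu$ with center in $W$, and let $A(v,\cdot)$ denote its log discrepancy. Then
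\[
A(v,X^\nu)=A(v,\Gamma)+(m-1)\,v(E)\ge2+2(m-1)=2m .
\]
So the minimal log discrepancy $\mld(W;X^\nu)$ is at least $2m$. Inversion of adjunction for a normal divisor in a smooth variety \cite{EMY} states that $\mld(W;X^\nu)=\mld(W;(\PP^N)^\nu,X^\nu)$. As $X^\nu$ has multiplicity at least two along $W$, blowing up a largest component of $W$ shows that the right side is at most $\codim W-2$.
\end{proof}

\section{Lines and cohomology in low degrees}\label{sec:lines}

Call a smooth embedded variety $Y$ with hyperplane class $h$ \emph{prime} if $\Pic Y=\Z h$ and $Y$ is covered by lines. In that case we write
\[
-K_Y=\tau h,\qquad \mu(Y)=2\tau-\dim Y,
\]
and we let $L_y\subset\PP(T_yY)$ be the set of directions of the lines in $Y$ through $y$. By Proposition~\ref{prop:structure}, $X$ is prime and $\mu(X)=m$. We recall three facts.

\begin{itemize}
\item[(L1)] If $-K_Y\equiv\tau h$ for an integer $\tau$ with $2\tau-\dim Y\ge3$, then $Y$ is prime. Indeed $b_2(Y)=1$ by \cite{Wi}, and by Mori's theorem $Y$ is covered by rational curves of anticanonical degree at most $\dim Y+1$, which must be lines.
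\item[(L2)] For $Y$ prime and $y$ general, $L_y$ is smooth of pure dimension $\tau-2$. If $\mu(Y)\ge3$, it is irreducible and spans $\PP(T_yY)$ \cite[\S\S1--2]{Hw}.
\item[(L3)] If $\ch_j(T_Y)=\gamma_jh^j$ for $j\le3$, then for general $y$ \cite[\S1]{AC}
\[
c_1(T_{L_y})=\Big(\gamma_2+\frac{\gamma_1}{2}-1\Big)h,\qquad
\ch_2(T_{L_y})=\Big(\gamma_3+\frac{\gamma_2}{2}+\frac{\gamma_1}{12}-\frac12\Big)h^2,
\]
where $h$ is now the hyperplane class of $L_y$. The first formula needs the hypothesis only for $j\le2$.
\end{itemize}

The first half of the next proof adapts the join argument of Deligne and Fulton--Lazarsfeld \cite[\S9]{FL}. We need it for all the sets $L_y$, including those that are singular or have excess dimension.

\begin{proposition}\label{prop:barth}
Let $Y$ be prime and contain a linear space $\PP^k$ with $k\ge2$. Suppose that either $2k<\mu(Y)$, or $2k=\mu(Y)$ and $b_{2k-2}(L_y)=1$ for general $y$. Then $H^{2i}(Y)=\Q h^i$ for all $i\le k$.
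\end{proposition}

\begin{proof}
In this proof $n=\dim Y$ and $\mu=\mu(Y)$. Let $M$ be the full Hilbert scheme of lines in $Y$, with universal line $p:U\to M$ and evaluation map $q:U\to Y$. Taking tangent directions identifies $U$ with a closed subset of $\PP(T_Y)$, with fibers $L_y$. Let $\hat U\subset T_Y$ and $\hat L_y\subset T_yY$ be the corresponding sets of nonzero vectors.

\smallskip
\emph{Step 1: $\tilde H^j(\hat L_y)=0$ for $j\le2k-2$ and every $y\in Y$.} Consider
\[
G=(\hat U\times_Y\hat U)/\C^*\subset\PP(T_Y\oplus T_Y).
\]
Say that a space has expected dimension $a$ if it is locally the zero set of $b$ functions on a manifold of dimension $a+b$. The constant sheaf on such a space lies in ${}^pD^{\ge a}$ for the perverse $t$-structure \cite[\S4.1]{BBD}. By deformation theory \cite[I.2]{Ko}, $M$ has expected dimension $\chi(N_{\ell/Y})=\tau+n-3$. Hence $U\times_YU$ has expected dimension $2\tau+n-4$, and $G$, which is a $\C^*$-bundle over it, has expected dimension $2\tau+n-3$. The derived direct image $\mathcal F$ of $\Q_G$ on $\PP(T_Y\oplus T_Y)$ therefore lies in ${}^pD^{\ge2\tau+n-3}$.

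The set $G$ is closed in a neighborhood of the diagonal $\Lambda=\{[v:v]\}$, and $G\cap\Lambda=U$. So $\mathcal F|_\Lambda=\Q_U$. Let $\Omega$ be the complement of $\Lambda$, and let $\mathcal K$ be the derived direct image with compact supports of $\mathcal F|_\Omega$ on $Y$. The map $\Omega\to Y$ is the affine morphism $[v:w]\mapsto[v-w]$ to $\PP(T_Y)$, followed by a proper morphism with fibers of dimension $n-1$. By \cite[4.1.2, 4.2.4]{BBD},
\[
\mathcal K\in{}^pD^{\ge2\tau-2}(Y)={}^pD^{\ge n+\mu-2}(Y).
\]
Hence $\mathcal H^j(\mathcal K)=0$ for $j\le\mu-3$. Moreover, if $\mathcal H^{\mu-2}(\mathcal K)$ is supported on a proper subvariety $\iota:D\to Y$, then it is zero. Indeed it equals $\iota_*\mathcal H^{\mu-2}(\iota^!\mathcal K)$, and $\iota^!\mathcal K\in{}^pD^{\ge n+\mu-2}(D)$ has no cohomology sheaves in degrees below $\mu-1$.

Since $G$ is a $\C^*$-bundle over a space that is proper over $Y$, base change gives $\mathcal H^j(\mathcal K)_y=H^j(G_y,L_y)$. The map $G_y\to L_y$, $[v:w]\mapsto[v]$, is a bundle with fiber $\hat L_y$ and structure group $\C^*$, and the diagonal is a section. There is thus a spectral sequence
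\[
H^a(L_y)\otimes\tilde H^b(\hat L_y)\Longrightarrow H^{a+b}(G_y,L_y).
\]
So the first nonzero group among the $\tilde H^j(\hat L_y)$ and the first among the $\mathcal H^j(\mathcal K)_y$ occur in the same degree. Consequently $\tilde H^j(\hat L_y)=0$ for $j\le\mu-3$ and all $y$. Also, $\tilde H^{\mu-2}(\hat L_y)$ vanishes for all $y$ if it vanishes for general $y$. When $\mu=2k$, the Gysin sequence of $\hat L_y\to L_y$ shows that this group has dimension $b_{2k-2}(L_y)-1$. This proves Step~1.

\smallskip
\emph{Step 2.} By Step~1 and the Gysin sequence, $H^j(\PP(T_yY))\to H^j(L_y)$ is bijective for $j\le2k-2$. It is trivially injective for $j=2k-1$. By the Leray spectral sequence,
\begin{equation}\label{eq:leray}
H^j(\PP(T_Y))\cong H^j(U)\qquad\text{for } j\le2k-2 .
\end{equation}
Write $U=\PP(S)$, with $S$ the tautological rank two bundle on $M$, and put $h'=c_1(S^*)-h$. The relative hyperplane class of $\PP(T_Y)$ restricts to $h'-h$ on $U$.

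We argue by induction on $i$, with $1\le i\le k$. Let $\alpha\in H^{2i}(Y)$. After subtracting a multiple of $h^i$ we may assume that $\alpha$ vanishes on $\PP^k$, and we must show that $\alpha=0$. Write
\[
q^*\alpha=p^*\beta+h\cdot p^*\gamma,\qquad \beta\in H^{2i}(M),\quad\gamma\in H^{2i-2}(M).
\]
By \eqref{eq:leray} and induction, $p^*\gamma$ is a form of degree $i-1$ in $h$ and $h'$. This form vanishes on the flag variety of points and lines in $\PP^k$, because $q^*\alpha$ does. On that flag variety $h$ and $h'$ satisfy no relation of degree less than $k$. Hence $p^*\gamma=0$ and $q^*\alpha=p^*\beta$.

Thus the two pullbacks of $\alpha$ to $U\times_MU$ agree. Now consider the projective scheme of chains of lines of a fixed length, with marked points $y_0,y_1,\dots,y_l$ and with $y_0$ fixed. The pullbacks of $\alpha$ by consecutive marked points agree, so they are all zero. Since $Y$ has Picard number one, $y_l$ maps this scheme onto $Y$ when $l$ is large \cite[IV.4.14]{Ko}. Pullback along a surjective morphism from a projective scheme to a projective manifold is injective in rational cohomology. Therefore $\alpha=0$.
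\end{proof}

The extra hypothesis for $2k=\mu(Y)$ is necessary: the Cayley plane has $\mu=8$ and $b_8=2$.

\section{Comparing two Chern characters}\label{sec:chern}

We return to $X$. Let $t_1,\dots,t_n$ be the Chern roots of $T_X$, put $t_0=0$, and define
\begin{equation}\label{eq:B}
B_j=\sum_{i=0}^n(\xi+h-2t_i)^j-(m+2)E^j-(d\xi-3E)^j\in H^{2j}(\Gamma).
\end{equation}
Fix $j\in\{3,5\}$ with $j\le m$. Since $N\ge n+2\ge2m+2$, we can choose a general linear space $T\subset(\PP^N)^\nu$ of dimension $m+j$. It misses $W$ by Proposition~\ref{prop:ordinary}. So $Z_T=Z\cap T$ is smooth of dimension $j-2$, and $\Gamma_T=\pi^{-1}(T)$ is the strict transform of $X^\nu\cap T$ in the blow-up $\tilde T$ of $T$ along $Z_T$. It is a smooth divisor of class $d\xi-2E$, where $E$ also denotes the exceptional divisor of $\tilde T$.

\begin{lemma}\label{lem:B}
If $j=3$, then $B_3=0$ on $\Gamma_T$. If $j=5$, then $B_5=\frac{10}{3}E^2B_3$ on $\Gamma_T$.
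\end{lemma}

\begin{proof}
The bundle $N^*_{X/\PP^N}(1)$ has Chern character $N+1-\sum_{i=0}^n\exp(h-t_i)$, and $\Gamma_T$ is cut out in $\Gamma$ by $N-\dim T$ divisors of class $\xi$. With $\Theta=(\dim T+1)\exp(\xi)-2$, the relative Euler sequence gives
\[
\ch(T_{\Gamma_T})=\Theta+\sum_{i=0}^n\big(\exp(t_i)-\exp(\xi+h-t_i)\big).
\]
Let $\mathcal N$ be the normal bundle of $Z_T$ in $T$. The differential of $\tilde T\to T$ is injective, with cokernel the bundle $\mathcal N/\mathcal O_E(E)$ on $E$ \cite[Lemma~15.4]{Fu}. Let $\iota$ be the inclusion of $E\cap\Gamma_T$ in $\Gamma_T$. By Grothendieck--Riemann--Roch and the normal sequence of $\Gamma_T\subset\tilde T$,
\[
\ch(T_{\Gamma_T})=\Theta-\iota_*\Big(\ch(\mathcal N)\,\frac{1-\exp(-E)}{E}\Big)+\exp(E)-\exp(d\xi-2E).
\]
Equate the two expressions and multiply by $-\frac12\exp(-(\xi+h)/2)$. Since $\xi+h=d\xi-E$, we obtain
\[
\sum_{i=0}^n\sinh\frac{\xi+h-2t_i}{2}
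=\iota_*\Big(\ch(\mathcal N)\exp(-d\xi/2)\,\frac{\sinh(E/2)}{E}\Big)+\sinh\frac{d\xi-3E}{2}.
\]
All points of $Z_T$ are ordinary, so the Hessian of $D_X$ gives an isomorphism $\mathcal N\cong\mathcal N^*(d)$. The odd components of $\ch(\mathcal N)\exp(-d\xi/2)$ therefore vanish. As $\dim Z_T\le3$, this class equals $m+2+\eta$ with $\eta\in H^4(Z_T)$. The components of degrees three and five of the identity now read
\[
B_3=24\,\iota_*\eta,\qquad B_5=80\,E^2\,\iota_*\eta .
\]
If $j=3$, then $Z_T$ is a curve and $\eta=0$.
\end{proof}

\begin{lemma}\label{lem:forms}
If a binary form of degree $j$ in $\xi$ and $E$ vanishes in $H^{2j}(\Gamma_T)$, then as a polynomial it is a multiple of $E\xi^{j-1}$.
\end{lemma}

\begin{proof}
The intersection number $E^a\xi^{m+j-1-a}$ on $\Gamma_T$ equals $d$ for $a=0$. It is zero for $1\le a\le m$, since $\dim Z_T=j-2$, and it equals $(-1)^m\,2\deg Z$ for $a=m+1$. Write the form as $\sum_{a\le j}c_aE^a\xi^{j-a}$. Pairing with $\xi^{m-1}$ gives $c_0=0$. If the largest $a$ with $c_a\ne0$ were at least two, the pairing with $E^{m+1-a}\xi^{a-2}$ would be nonzero.
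\end{proof}

\begin{proposition}\label{prop:twelve}
Suppose that $b_4(X)=b_6(X)=1$. Then $md=12e$, so that $(m,d)$ is one of
\[
(8,3),\quad(9,4),\quad(10,6),\quad(11,12).
\]
Moreover $c_1(T_X)=6e\,h$, $\ch_2(T_X)=d\,h^2$ and $\ch_3(T_X)=0$. Finally, $b_8(X)$ and $b_{10}(X)$ are not both equal to one.
\end{proposition}

\begin{proof}
Write $\sum_{i=0}^n(h-2t_i)^k=\beta_kh^k$ for $k\le3$. By Proposition~\ref{prop:structure}, $\beta_0=me+1$ and $\beta_1=1-m$. We have
\[
E=e\xi-h,\qquad d\xi-3E=3h-(2e-1)\xi .
\]
So \eqref{eq:B} expresses $B_3$ as a cubic form in $\xi$ and $h$. By Lemmas~\ref{lem:B} and~\ref{lem:forms}, this form equals $\kappa E\xi^2$ for some $\kappa\in\Q$. The coefficients of $\xi^3,\xi^2h,\xi h^2,h^3$ give
\begin{align*}
me+1-(m+2)e^3+(2e-1)^3&=\kappa e,\\
3(1-m)+3(m+2)e^2-9(2e-1)^2&=-\kappa,\\
3\beta_2-3(m+2)e+27(2e-1)&=0,\\
\beta_3+(m+2)-27&=0 .
\end{align*}
The first two equations simplify to
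\[
\kappa=(e-1)(6e-6-md),\qquad\kappa=(e-1)(30e-6-3md).
\]
Since $e\ge2$, we get $md=12e$ and $\kappa=-6(e^2-1)$. Thus $m=12-12/d$ with $d\ge3$, which gives the four pairs. The index of $X$ is $(n+m)/2=md/2=6e$.

The last two equations give $\beta_2=n-16e+9$ and $\beta_3=25-m$. On the other hand, if $\ch_k(T_X)=\gamma_kh^k$, then
\[
\beta_2=n+1-24e+8\gamma_2,\qquad\beta_3=n+1-36e+24\gamma_2-48\gamma_3 .
\]
Hence $\gamma_2=e+1$, and $\gamma_3=0$ because $n+m=12e$.

Suppose now that also $b_8(X)=b_{10}(X)=1$. Then $B_5$ is a quintic form in $\xi$ and $h$. Since $m\ge5$, the two lemmas show that $B_5-\frac{10}{3}\kappa E^3\xi^2$ is a multiple of $E\xi^4$. In particular its coefficient of $\xi^2h^3$ vanishes:
\[
10\beta_3+10(m+2)e^2-270(2e-1)^2+\tfrac{10}{3}\kappa=0 .
\]
Substituting $\beta_3$ and $\kappa$ turns this into $(e-1)(md-108e)=0$, which contradicts $md=12e$.
\end{proof}

\section{Discriminants with small singular locus}\label{sec:small}

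We now assume $m\ge6$ and write $L=L_x$ for a general point $x\in X$. When $L$ is prime, $L'$ denotes the variety of lines through a general point of $L$. By Proposition~\ref{prop:structure}, $X$ contains a smooth quadric of dimension $m$ through $x$. So $X$ contains a linear space of dimension $\lfloor m/2\rfloor$, and $L$ contains one of dimension $\lfloor m/2\rfloor-1$. These suffice for every application of Proposition~\ref{prop:barth} below.

We use two classification theorems. By Mukai \cite{Mu}, a prime tenfold of index $8$ is either a complete intersection of codimension at most three or the spinor tenfold. By Mok \cite{Mo}, a prime variety $Y$ is isomorphic to a given irreducible compact Hermitian symmetric space if $L_y$, for general $y$, is projectively equivalent to the variety of lines through a point of that space. For $G(2,b+3)$, $E_6/P_1$ and $E_7/P_7$, these varieties of lines are the Segre variety $\PP^1\times\PP^b$, the spinor tenfold in $\PP^{15}$, and $E_6/P_1\subset\PP^{26}$.

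\begin{proposition}\label{prop:seven}
If $m\ge7$, then either $m=8$ and $X\cong E_6/P_1$, or $m=9$ and $X\cong E_7/P_7$.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:barth} with $k=3$ gives $b_4(X)=b_6(X)=1$, so Proposition~\ref{prop:twelve} applies. By (L2) and (L3),
\[
\dim L=6e-2,\qquad c_1(T_L)=4e\,h,\qquad\ch_2(T_L)=e\,h^2 .
\]
By (L1), $L$ is prime with $\mu(L)=2e+2$. A second application of (L2) and (L3) shows that $L'$ spans $\PP^{6e-3}$, with
\[
\dim L'=4e-2,\qquad c_1(T_{L'})=(3e-1)h .
\]

If $m=11$, Proposition~\ref{prop:barth} with $k=5$ gives $b_8(X)=b_{10}(X)=1$, contrary to Proposition~\ref{prop:twelve}.

If $m=10$, then $e=5$ and $\mu(L)=12$. Proposition~\ref{prop:barth} for $L$, with $k=4$, gives $b_8(L)=1$. The second case of that proposition then applies to $X$ with $k=5$, and we reach the same contradiction.

If $m=8$, then $e=2$, and $L$ is a prime tenfold of index $8$ that spans $\PP^{15}$. It is the spinor tenfold by Mukai's theorem, so $X\cong E_6/P_1$ by Mok's theorem.

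If $m=9$, then $e=3$, and $L'$ is a prime tenfold of index $8$ that spans $\PP^{15}$. As before, $L\cong E_6/P_1$. Since $L$ is prime and spans $\PP^{26}$, its embedding is the standard one. So $X\cong E_7/P_7$.
\end{proof}

It remains to exclude $m=6$. Let $SY$ be the secant variety of a smooth nondegenerate variety $Y$, and let $\delta(Y)=2\dim Y+1-\dim SY$ be its secant defect. One calls $Y$ an \emph{LQEL manifold} if two general points lie on a quadric of dimension $\delta(Y)$ contained in $Y$. We need the following results, in which $y\in Y$ is general.

\begin{itemize}
\item[(S1)] We have $b_{2i}(Y)=1$ for $2i<\delta(Y)$. This is Barth's theorem \cite{Ba}, applied to an isomorphic projection of $Y$ into $\PP^{\dim SY}$.
\item[(S2)] If $Y$ is prime, $\mu(Y)\ge3$ and $SL_y=\PP(T_yY)$, then two general points of $Y$ lie on an irreducible conic \cite[Theorem~3.14]{HK}. In that case $\delta(Y)\ge\mu(Y)$, and equality implies that $Y$ is an LQEL manifold \cite[Proposition~3.2]{IR08}.
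\item[(S3)] An LQEL manifold $Y$ with $\delta(Y)\ge3$ is prime with $\mu(Y)=\delta(Y)$. Moreover $L_y\subset\PP(T_yY)$ is a nondegenerate, linearly normal LQEL manifold of secant defect $\delta(Y)-2$. See \cite[Theorem~2.3]{Ru} and \cite[Proposition~1.3]{IR08}.
\item[(S4)] A linearly normal LQEL manifold with $\delta=2$ and $b_2>1$ is a Segre variety $\PP^a\times\PP^b$. Indeed, by \cite[Theorem~2.2]{IR10}, the other linearly normal conic-connected manifolds with $b_2>1$ are hyperplane sections of Segre varieties and inner projections of quadratic Veronese varieties. These have $\delta=1$.
\end{itemize}

\begin{proposition}\label{prop:six}
The case $m=6$ does not occur.
\end{proposition}

\begin{proof}
Suppose $m=6$. Then $n=6e\ge12$, and $L\subset\PP^{n-1}$ has dimension $l=n/2+1\ge7$. Proposition~\ref{prop:barth} with $k=2$ gives $b_4(X)=1$, so $b_6(X)>1$ by Proposition~\ref{prop:twelve}. The second case of Proposition~\ref{prop:barth}, with $k=3$, then forces $b_4(L)>1$.

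By (S1), $\delta(X)\le6$ and $\delta(L)\le4$. Hence $\dim SL\ge2l-3=n-1$. By (S2), $X$ is an LQEL manifold with $\delta(X)=6$. By (S3), applied twice, $L$ is prime and linearly normal with $\mu(L)=4$, and $L'\subset\PP^{l-1}$ is a linearly normal LQEL manifold of dimension $l/2$ and secant defect $2$.

Since $b_4(L)>1$, the second case of Proposition~\ref{prop:barth} for $L$, with $k=2$, gives $b_2(L')>1$. By (S4), $L'=\PP^a\times\PP^b$ with
\[
(a+1)(b+1)=l=2(a+b).
\]
So $(a-1)(b-1)=0$. Say $a=1$. Then $l=2b+2$, so $b\ge3$, and $L\cong G(2,b+3)$ by Mok's theorem. Linear normality of $L$ gives $\binom{b+3}{2}=n=4b+2$. The only solutions are $b=1$ and $b=2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Part (4) follows from Proposition~\ref{prop:structure}. If $\sigma(X)\ge8$, Propositions~\ref{prop:seven} and~\ref{prop:six} show that either $\sigma(X)=10$ and $X\cong E_6/P_1$, or $\sigma(X)=11$ and $X\cong E_7/P_7$. As $h$ generates $\Pic X$, the variety $X$ is the minimal embedding or an isomorphic projection of it. Examples~\ref{ex:severi} and~\ref{ex:freud} list these projections and give the converse statements. Together with Example~\ref{ex:cubic}, they realize all eight values.
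\end{proof}

\section{The range of the iterated method}\label{sec:range}

Corollary~\ref{cor:main} follows from Theorem~\ref{th:main} and the criterion below. For toric varieties the criterion is \cite[Theorem~4.4]{DDM}, and we use the same argument by biduality.

\begin{proposition}\label{prop:exact}
Let $X$ be smooth, nondegenerate and non-defective, and let $1\le r\le n$. Schl\"afli's method for $r+1$ equations on $X$ is exact if and only if $\sigma(X)\ge r+2$.
\end{proposition}

\begin{proof}
Put $P_\lambda=\sum\lambda_ip_i$, and let $\Sigma$ be the set of tuples such that $\nabla D_X(P_\lambda)=0$ for some $\lambda\ne0$. The derivative of $D_X(P_\lambda)$ with respect to $\lambda_i$ is $\langle p_i,\nabla D_X(P_\lambda)\rangle$. By \eqref{eq:grad},
\[
(ID_{r,X}=0)=(MD_{r,X}=0)\cup\Sigma .
\]
If $\sigma(X)\le r$, then every tuple lies in $\Sigma$ and $ID_{r,X}=0$.

If $\sigma(X)=r+1$, then $\Sigma$ contains a hypersurface. Let $p_0\in X^\nu$ be general. Since $X$ is nondegenerate, the tangent hyperplane to $X^\nu$ at $p_0$ contains no component of $\sing(X^\nu)$. A general $\PP^r$ through $p_0$ in this hyperplane therefore misses $\sing(X^\nu)$. Hence $\Sigma$ does not contain $(MD_{r,X}=0)$, and $ID_{r,X}$ has a second irreducible factor.

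If $\sigma(X)\ge r+2$, then $\Sigma$ has codimension at least two. So $ID_{r,X}$, which has degree $(r+1)d(d-1)^r$, is a power of $MD_{r,X}$ up to a constant. A general $\PP^{r+1}$ meets $X^\nu$ in a smooth hypersurface, whose dual has degree $d(d-1)^r$. On tuples in this $\PP^{r+1}$, the polynomial $MD_{r,X}$ vanishes exactly when $p_0\wedge\dots\wedge p_r$ lies on the cone over that dual. Therefore $\deg MD_{r,X}\ge(r+1)d(d-1)^r$, and the exponent is one.
\end{proof}

\end{document}
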